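# Every rational number close to 1 is the Turán density of a single hypergraph

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge3$ we show that every rational number in some interval $[1-\delta_k,1)$ is the Turán density of a single $k$-uniform hypergraph. For $k\ge4$ the same holds for every real algebraic number in the interval. Hence, in every uniformity $k\ge 3$, the set of Turán densities of single hypergraphs is not well-ordered, contains every countable order type, and has uncountably many accumulation points. This settles a conjecture and several questions of Conlon and Schülke.

## 1. Introduction

For a family $\mathcal F$ of $k$-uniform hypergraphs ($k$-graphs), let $\pi(\mathcal F)=\lim_{n\to\infty}\mathrm{ex}(n,\mathcal F)/\binom nk$ be its Turán density. Let
$$\Pi^{(k)}\subseteq\Pi^{(k)}_{\rm fin}\subseteq\Pi^{(k)}_\infty$$
be the sets of Turán densities of single $k$-graphs, of finite families, and of arbitrary families.

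For graphs these sets are well-ordered, by the Erdős–Stone–Simonovits theorem. Erdős's jump conjecture predicted the same for hypergraphs. Frankl and Rödl [6] disproved it for $\Pi^{(k)}_\infty$. Pikhurko [11] showed that $\Pi^{(k)}_\infty$ is the closure of $\Pi^{(k)}_{\rm fin}$, and Liu and Pikhurko [10] showed that it contains an interval ending at $1$ for every $k\ge3$.

Less is known about one forbidden hypergraph. Conlon and Schülke [3, 4] proved that $\Pi^{(k)}$ has infinitely many accumulation points for $k\geq 3$, by constructing increasing sequences of densities. In [4] they posed the problem of showing that $\Pi^{(k)}$ is not well-ordered, and conjectured that it contains every countable order type. They also suggested that the same may hold for $-\Pi^{(k)}$, and that there may be uncountably many accumulation points. The strongest later results that we know of are these.

* Ai, Ding, Liu and Yang [1] showed that $\Pi^{(k)}$ contains algebraic numbers of arbitrarily large degree.
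* Xiao and Yang [12] showed that every real number field is generated by some element of $\Pi^{(k)}$.
* Chen and Liu [2] showed that the closure of $\Pi^{(k)}$ is $\{0\}\cup[k!/k^k,1]$ for all sufficiently large $k$. This answers the Conlon–Schülke questions for large $k$.

We realise prescribed values exactly, in every uniformity.

**Theorem 1.** *For every $k\ge3$ there is $\delta_k>0$ such that every rational number in $[1-\delta_k,1)$ belongs to $\Pi^{(k)}$. If $k\ge4$, then every real algebraic number in $[1-\delta_k,1)$ belongs to $\Pi^{(k)}$.*

Every countable linear order embeds in the rationals of any interval, so we obtain the following.

**Corollary 2.** *For every $k\ge3$, both $\Pi^{(k)}$ and $-\Pi^{(k)}$ contain subsets of every countable order type. Every point of $[1-\delta_k,1)$ is the limit of a strictly decreasing sequence in $\Pi^{(k)}$.*

Our interval is shorter than that of [2], but the theorem covers all $k\ge3$ and concerns $\Pi^{(k)}$ itself rather than its closure. For $k\ge4$ it strengthens the ordinary-density case of [12], from a prescribed field to a prescribed number. Since $\Pi^{(k)}_\infty$ is closed, it also implies the interval theorem of [10].

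**Method.** Our starting point is the idea by which Li, Liu, Schülke and Sun [9] showed that codegree Turán densities accumulate from above. They attach a test hypergraph to the common neighbourhood of each of many vertex tuples. In a dense host that neighbourhood is large, so the test embeds. In the extremal construction the neighbourhood of some tuple misses whole vertex classes, so the test does not embed. We use the tree form of this attachment from [1].

As in [12], we then take the product of a finite forbidden family and show that a colouring of the product is controlled by one coordinate. The conversion in [12] adds a number of vertex classes that depends on the construction, which changes the density. We have two new ingredients.

1. Attaching tests to suitable triples of the product forces exact dependence on one coordinate. An induction then avoids adding any classes (Section 3).
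2. The required numbers can be encoded by constructions of unbounded size whose relevant complexity is bounded in terms of $k$ alone (Sections 4 and 5).

Apart from supersaturation, the only external result used in the proof is Theorem 3 below.

## 2. Patterns and witnesses

Fix $k\ge3$. A *pattern* $P$ is a finite nonempty set $V(P)$ with a set $E(P)\subseteq V(P)^k$ of *edges* that is closed under permuting coordinates and contains no constant tuple. All other $k$-tuples are *non-edges*. A $k$-graph is a pattern in which every edge has distinct entries. A set $C$ is *independent* if $C^k$ contains no edge.

We write $P\to P'$ if there is a homomorphism, that is, a map $V(P)\to V(P')$ taking edges to edges. A *blow-up* of $P$ is a $k$-graph with parts indexed by $V(P)$, in which $k$ distinct vertices form an edge exactly when their indices do. Thus a $k$-graph $F$ lies in a blow-up of $P$ if and only if $F\to P$.

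For $w\in\mathbb R_{\ge0}^{V(P)}$ put $|w|=\sum_v w_v$, and define
$$N_P(w)=\sum_{(v_1,\dots,v_k)\notin E(P)}w_{v_1}\cdots w_{v_k},\qquad \nu(P)=\min_{|w|=1}N_P(w),\qquad \Lambda(P)=\nu(P)^{-1/(k-1)}.$$
The largest limiting density of blow-ups of $P$ is $1-\nu(P)$. Maximising $ks-\nu(P)s^k$ over $s\ge0$ gives
$$(k-1)\Lambda(P)=\max_{w\ge0}\bigl(k|w|-N_P(w)\bigr),\tag{1}$$
and every maximiser has $|w|=\Lambda(P)$. We call $P$ *minimal* if every maximiser is strictly positive. For patterns with at least two vertices, this says that deleting any vertex lowers $\Lambda$.

The *join* $P*P'$ is the disjoint union of $P$ and $P'$ together with all tuples that meet both. By (1),
$$\Lambda(P*P')=\Lambda(P)+\Lambda(P')$$
(cf. Grosu [7]), and a join of minimal patterns is minimal. Let $I_r$ be the join of $r$ one-vertex patterns, so that $\Lambda(I_r)=r$.

The following is the non-recursive case of [11, Theorem 3].

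**Theorem 3 (Pikhurko).** *Let $P$ be a minimal pattern with at least two vertices. There is a finite family $\mathcal F$ of $k$-graphs such that, for all $n$, $\mathrm{ex}(n,\mathcal F)$ is the maximum size of an $n$-vertex blow-up of $P$, and every extremal $\mathcal F$-free $k$-graph is a blow-up of $P$.*

By minimality, all parts of these extremal blow-ups grow with $n$. Also, a $k$-graph $H$ with $\Lambda(H)>\Lambda(P)$ has large blow-ups of limiting density above $\pi(\mathcal F)$. Hence:

**(P)** No member of $\mathcal F$ maps to $P$, and some member maps to each $k$-graph $H$ with $\Lambda(H)>\Lambda(P)$.

Call a $k$-graph $F$ *$\lambda$-unavoidable* if $F\to H$ for every $k$-graph $H$ with $\Lambda(H)>\lambda$. This property is preserved by disjoint unions and by increasing $\lambda$. A *witness* for $P$ is a $\Lambda(P)$-unavoidable $k$-graph $F$ with $F\not\to P$.

**Lemma 4.** *If $F$ is a witness for $P$, then $\pi(F)=1-\nu(P)$.*

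*Proof.* Blow-ups of $P$ are $F$-free, which gives the lower bound. For fixed $\eta>0$, a large $k$-graph $H$ of density at least $1-\nu(P)+\eta$ has $\nu(H)<\nu(P)$, as the uniform weighting shows. So $F\to H$. By supersaturation, $\pi(F)$ equals the limiting maximum density of $k$-graphs $H$ with $F\not\to H$ (see [8, Section 2]). ∎

## 3. From a finite family to one hypergraph

### 3.1 Attaching tests

A *host* is a $k$-graph $H$ together with a strictly positive maximiser $w$ of (1). Deleting the vertices of weight zero turns any $k$-graph into a host with the same $\Lambda$. So it suffices to check unavoidability on hosts.

For a $j$-tuple $\mathbf x$ of vertices of a host, with $1\le j<k$, put
$$\bar d(\mathbf x)=\sum_{\mathbf y\in V(H)^{k-j}:\ (\mathbf x,\mathbf y)\notin E(H)}w_{y_1}\cdots w_{y_{k-j}}.$$
Differentiating (1) gives $\bar d(x)=1$ for every vertex $x$. Therefore $N_{H[U]}(w|_U)\le w(U)$ for every nonempty $U\subseteq V(H)$, and (1) gives
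$$\Lambda(H[U])\ge w(U).\tag{2}$$

Let $0<\theta\le1$. For $1\le j<k$, call a $j$-tuple $\mathbf x$ *$\theta$-light* if $\bar d(\mathbf x)\le\theta^{k-j}$. Call a $k$-tuple $\theta$-light if it is an edge. If $\mathbf x$ is a $\theta$-light $j$-tuple and $j<k$, then
$$w\bigl(\{y:(\mathbf x,y)\text{ is not }\theta\text{-light}\}\bigr)\le\theta.\tag{3}$$
For $j=k-1$ this is the definition. For smaller $j$ it follows from $\bar d(\mathbf x)=\sum_yw_y\bar d(\mathbf x,y)$.

Let $T$ be a $k$-graph, and let $\mathbf x$ be a tuple of $j$ distinct vertices, where $0\le j\le k$. The *$T$-tree on $\mathbf x$* is defined recursively, as in [1].

* If $j=k$, it is the single edge $\mathbf x$.
* If $j<k$, add a copy of $T$ on new vertices. For each vertex $y$ of this copy, add a $T$-tree on $(\mathbf x,y)$, again using new vertices.

**Lemma 5.**

*(a) Let $C$ be independent in $P$, and suppose $T\not\to P-C$. Then no homomorphism from the $T$-tree on $\mathbf x$ to $P$ maps all of $\mathbf x$ into $C$.*

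*(b) Let $T$ be $(\lambda-\theta)$-unavoidable, and let $(H,w)$ be a host with $|w|>\lambda$. If $j\ge1$, every map of $\mathbf x$ to a $\theta$-light tuple extends to a homomorphism from the $T$-tree on $\mathbf x$ to $H$.*

*Proof.* Both parts are clear for $j=k$, and we use downward induction on $j$.

For (a), some vertex $y$ of the first copy of $T$ must map into $C$. Apply induction to $(\mathbf x,y)$.

For (b), by (3) the vertices that extend the image of $\mathbf x$ to a $\theta$-light tuple have weight greater than $\lambda-\theta$. By (2), the first copy of $T$ can be mapped into this set. Apply induction to each $(\mathbf x,y)$. ∎

The next lemma is a special case of the suspension theorem of [1].

**Lemma 6.** *Every $I_r$ with $r\geq1$ has a witness.*

*Proof.* A single edge is a witness for $I_1$. Let $T$ be a witness for $I_r$, and let $T'$ be the $T$-tree on the empty tuple. Lemma 5(a) gives $T'\not\to I_{r+1}$. Given a host with $|w|>r+1$, map the first copy of $T$ into it. Every vertex is $1$-light, so Lemma 5(b) extends this map to $T'$. ∎

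### 3.2 Forcing one coordinate

Call three distinct points of a product $V_1\times\dots\times V_m$ a *flat triple* if they take at most two values in each coordinate. The following is a form of Yablonskii's lemma from many-valued logic [13].

**Lemma 7.** *Suppose that a colouring of $V_1\times\dots\times V_m$ uses at least three colours, but at most two on each flat triple. Then it is a function of one coordinate.*

*Proof.* Choose a coordinate $i$ on which the colouring depends. View the colouring as a matrix with columns indexed by $V_i$ and rows indexed by the product of the other factors. Every $2\times2$ submatrix has at most two colours. Fix a nonconstant row.

If this row has different colours $a,b$ in two columns, then both columns use only $a$ and $b$. So if the row had just two colours, the whole matrix would too. Hence the row has at least three colours. A column that meets it in colour $a$ then uses only colours in $\{a,b\}\cap\{a,b'\}=\{a\}$, where $b,b'$ are two other colours of the row. Thus every column is constant. ∎

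Let $P$ be partitioned into nonempty independent sets, called *classes*, and let $D\ge k$. A vertex $v$ *represents* a sequence $v_1,\dots,v_D$ of vertices if the following holds for every $(k-1)$-tuple $\mathbf y$:

> if $(v,\mathbf y)$ is a non-edge, then $(v_r,\mathbf y)$ is a non-edge for at least $k$ indices $r$.

For example, a vertex that occurs $k$ times in the sequence represents it. Call $P$ *$D$-tame* if every sequence of $D$ vertices from one class has a representative. A join of $D$-tame patterns is $D$-tame, because all tuples that meet two factors are edges.

From now on, fix
$$\theta=(2/3)^{1/(k-1)}.$$

**Proposition 8.** *Let $P$ be a minimal $D$-tame pattern with at least three classes and with $\lambda:=\Lambda(P)\ge D^k$. Suppose that for each $j\in\{1,3\}$ and each union $Z$ of $j$ classes, some $(\lambda-j\theta)$-unavoidable $k$-graph does not map to $P-Z$. Then $P$ has a witness.*

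*Proof.* For $j\in\{1,3\}$, let $T_j$ be the disjoint union of the given $k$-graphs over all choices of $Z$. Then $T_j$ is $(\lambda-j\theta)$-unavoidable, and it does not map to $P$ with any $j$ classes deleted.

The complete $k$-graph $K_D$ on $[D]$ is $\lambda$-unavoidable. Indeed, in a host with $|w|>\lambda$, choose $D$ independent random vertices with distribution $w/|w|$. The expected number of $k$-subsets of $[D]$ sent to non-edges is $\binom Dk|w|^{1-k}<1$.

Let $\mathcal F=\{F_1,\dots,F_m\}$ be given by Theorem 3, and put
$$X_i=F_i\sqcup K_D\sqcup T_1,\qquad X=X_1\times\dots\times X_m.$$
A $k$-tuple is an edge of $X$ when its projection to every factor is an edge. Construct $F$ from $X$ as follows. For each flat triple $S$ of $X$, add a new copy $T_S$ of $T_3$. Then add a $T_1$-tree on $(x,y)$ for every $x\in S$ and $y\in V(T_S)$.

*$F$ is $\lambda$-unavoidable.* Let $(H,w)$ be a host with $|w|>\lambda$. By (P), some $F_i$ maps to $H$, and hence so does $X_i$. Composing with the projection gives a homomorphism $X\to H$ under which each flat triple $S$ has at most two images.

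For a vertex $h$ of $H$ we have $\sum_yw_y\bar d(h,y)=1$. So the vertices $y$ for which $(h,y)$ is not $\theta$-light have weight at most $\theta^{2-k}=3\theta/2$. The vertices that form a $\theta$-light pair with every image of $S$ therefore have weight greater than $\lambda-3\theta$. By (2), we can map $T_S$ into this set. Lemma 5(b) extends the map to all the trees. Thus $F\to H$.

*$F$ does not map to $P$.* Suppose that $\varphi:F\to P$ is a homomorphism. Colour each vertex of $F$ by the class of its image.

By Lemma 5(a), no colour of a flat triple $S$ appears on $T_S$. By the choice of $T_3$, the triple $S$ has at most two colours. The diagonal copy of $T_1$ in $X$ receives every colour. So by Lemma 7, the colouring of $X$ is a function of one coordinate $i$.

For $h\in V(F_i)$ and $r\in[D]$, let $x_r(h)\in V(X)$ have $i$th coordinate $h$ and all other coordinates equal to the vertex $r$ of $K_D$. The vertices $\varphi(x_1(h)),\dots,\varphi(x_D(h))$ lie in one class. Let $\psi(h)$ be a representative of this sequence.

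Suppose that an edge $(h_1,\dots,h_k)$ of $F_i$ is sent by $\psi$ to a non-edge. For $a=1,\dots,k$ in turn, replace the entry $\psi(h_a)$ by some $\varphi(x_{r_a}(h_a))$ so that the tuple remains a non-edge. There are at least $k$ choices of $r_a$ at each step, so we can take $r_1,\dots,r_k$ distinct. But then $(x_{r_1}(h_1),\dots,x_{r_k}(h_k))$ is an edge of $X$ that $\varphi$ sends to a non-edge, which is impossible. Hence $\psi:F_i\to P$ is a homomorphism, contradicting (P). ∎

### 3.3 Self-joins

**Proposition 9.** *Let $A$ be a minimal $D$-tame pattern with $q\ge4$ classes and $\Lambda(A)\ge q-1+\theta$. Then*
$$1-\frac{\nu(A)}{m^{k-1}}\in\Pi^{(k)}\qquad\text{for every integer }m\ge D^k.$$

*Proof.* Let $P_{m,r}$ be the join of $m$ copies of $A$ and $r$ single vertices. It is minimal and $D$-tame, and $\Lambda(P_{m,r})=m\Lambda(A)+r$. We show by induction on $m$ that it has a witness whenever
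$$m(q-3)+r\ge D^k.\tag{4}$$
For $m=0$ this is Lemma 6.

Let $m\ge1$ and $\lambda=\Lambda(P_{m,r})$. By (4), $\lambda\ge D^k$. Let $Z$ be a union of $j\in\{1,3\}$ classes. Choose $a$ copies of $A$, where $1\le a\le j$, including all copies that meet $Z$. Collapsing each remaining class of these copies to one vertex gives
$$P_{m,r}-Z\ \to\ P':=P_{m-a,\;r+aq-j}.$$
Passing to $P'$ increases the left side of (4) by $3a-j\ge0$. So $P'$ has a witness, and this witness does not map to $P_{m,r}-Z$. It is $(\lambda-j\theta)$-unavoidable, because
$$\Lambda(P')=\lambda+a(q-\Lambda(A))-j\le\lambda+j(1-\theta)-j=\lambda-j\theta.$$
Proposition 8 completes the induction.

Finally, apply Lemma 4 to $P_{m,0}$, which has $\nu(P_{m,0})=\nu(A)/m^{k-1}$. ∎

The threshold for $m$ depends only on $D$ and $k$. It remains to prescribe $\nu(A)$ while keeping $D$ fixed.

## 4. Encoding numbers by sparse polynomials

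Call a polynomial *$K$-sparse* if its coefficients have absolute value at most $K$, each variable occurs in at most $K$ monomials, and there are at most $K$ monomials of degree one. We write $\|\cdot\|$ for the Euclidean norm and the corresponding operator norm. In this section, constants in $O(\cdot)$ are absolute.

**Proposition 10.** *There is an absolute integer $K\geq1$ with the following property. For every rational $\varepsilon\in(0,1]$ and every algebraic $\xi\in[0,1]$, there are a finite set $V$, $K$-sparse polynomials $G_2,G_3,G_4\in\mathbb Z[y_v:v\in V]$, and a point $y^*\in\mathbb R^V$ such that:*

*(a) $G_2$ has degree at most two, and its homogeneous quadratic part is at least $\|y\|^2$;*

*(b) $G_3$ and $G_4$ are homogeneous of degrees three and four, and both are zero if $\xi$ is rational;*

*(c) $y^*$ is a critical point of $G=G_2+\varepsilon G_3+\varepsilon^2G_4$, and $G(y^*)=\xi$;*

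*(d) all coordinates of $y^*$ are positive, and their sum is less than $1$.*

We first encode a rational number using bounded integers.

**Lemma 11.** *For every rational $c\in[1/2,3/2]$ there are an invertible integer matrix $B$ and a $0/1$ vector $b$ with at most five ones such that $\|B^{-1}b\|^2=c$. All absolute row and column sums of $B$ and $B^{-1}$ are at most $12$. In particular, $\|B^{-1}\|\le12$.*

*Proof.* Choose $p\ge3$ so that the odd part of the denominator of $c$ divides $2^p-1$. Then $c'=c(1-2^{-p})^2$ is a dyadic rational in $(1/3,5/3)$. The sums $\sum_{i=1}^hn_i4^{-i}$ with $n_i\in\{1,\dots,5\}$ include every multiple of $4^{-h}$ between $\frac13(1-4^{-h})$ and $\frac53(1-4^{-h})$. So $c'$ is such a sum for some $h\ge p$.

Take an index set with $n_i$ elements on level $i$, for $1\le i\le h$, and distinguish one element on each level. Let $\sigma$ send all of level $i\ge2$ to the distinguished element of level $i-1$, and all of level $1$ to the distinguished element of level $p$. Define $(Sy)_v=y_{\sigma(v)}$, let $B=2I-S$, and let $b$ be the indicator vector of level $1$.

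The vector $y$ with value $2^{-i}/(1-2^{-p})$ on level $i$ satisfies $By=b$ and $\|y\|^2=c$.

Each element has at most ten $\sigma$-preimages, which gives the bounds for $B$. For the inverse, use $B^{-1}=\sum_{j\ge0}2^{-j-1}S^j$. Each row of $S^j$ sums to $1$. A $\sigma^j$-preimage of an element on level $i$ lies on one of the levels $1,\dots,j$ or $i+j$, so each column of $S^j$ sums to at most $5(j+1)$. Hence $B^{-1}$ has row sums $1$ and column sums at most $10$. ∎

*Proof of Proposition 10.*

**Step 1: rational coefficients.** We first obtain $O(1)$-sparse polynomials satisfying (a)–(c), where $G_2$ may have rational coefficients and the critical point $x^*$ satisfies $\|x^*\|_1\le1$.

If $\xi$ is rational, take no variables and $G_2=\xi$. Otherwise, let $\phi$ be the minimal polynomial of $\xi$, of degree $m$. For a small rational $\eta>0$, choose a rational $a$ with $|a-\xi|\le\eta^2$. Put
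$$\tau=\frac{\xi-a}{\eta},\qquad \psi(T)=T-\frac{\phi(a+\eta T)}{\eta\,\phi'(a)}=\sum_{j=0}^m\psi_jT^j.$$
Then $\psi(\tau)=\tau$. Since $\phi'(\xi)\ne0$, the number $\tau$ and all the rational numbers $\psi_j$ tend to $0$ as $\eta\to0$.

Consider the following system in the variables $y=(e_j,b_j,g_j,h_j)_{0\le j\le m}$, with parameters $c_j$:
$$\begin{aligned}
4e_0&=1,&4e_j&=e_{j-1}&&(1\le j\le m),\\
4g_0&=h_0,&4g_j&=g_{j-1}&&(1\le j\le m),\\
&&4b_j&=c_je_j&&(0\le j\le m),\\
4h_m&=b_m,\qquad&4h_j&=b_j+\varepsilon g_jh_{j+1}&&(0\le j<m).
\end{aligned}$$
Set $e_j=4^{-j-1}$ and $g_j=4^{-j-1}\tau$, and solve the last two lines. This gives $h_0=\sum_j\kappa_jc_j\tau^j$, where the $\kappa_j$ are positive rationals depending only on $j$ and $\varepsilon$. Choose $c_j=\psi_j/\kappa_j$. Then $h_0=\tau$, so we have a solution $y^*$ of the whole system. As $\eta\to0$, the $c_j$ and all coordinates of $y^*$ other than the $e_j$ tend to $0$. We may assume that $\eta\le1$ and $|c_j|\le1$.

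Write the system as $4y=f(y)$, and let $J$ be the matrix of the linear part of $f$. Its entries have absolute value at most $1$, with at most one nonzero entry in each row and two in each column. So $\|J\|\le2$, and the singular values of $R=4I-J$ lie in $[2,6]$.

Introduce one multiplier $\mu_v$ for each equation. With $x=(y,\mu)$, put
$$\mathcal L(x)=a+\eta h_0+\sum_v\mu_v\bigl(4y_v-f_v(y)\bigr).$$
The point $(y^*,\mu)$ is critical for $\mathcal L$ exactly when
$$(4I-f'(y^*))^{\mathsf T}\mu=-\eta\,\mathbf 1_{h_0},$$
where $f'$ is the Jacobian matrix and $\mathbf 1_{h_0}$ is the coordinate vector of $h_0$. As $\eta\to0$ the dimension is fixed and $f'(y^*)-J\to0$. So for small $\eta$ there is a solution $\mu^*$, and it tends to $0$. Since $\sum_j e_j<1/3$, we can fix $\eta$ so that $x^*=(y^*,\mu^*)$ has $\|x^*\|_1\le1$. We have $\mathcal L(x^*)=a+\eta\tau=\xi$.

Following the exact penalty idea of Di Pillo and Grippo [5], put
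$$G=\mathcal L+\|\nabla\mathcal L\|^2.$$
Then $x^*$ is a critical point of $G$ with value $\xi$.

Write each partial derivative of $\mathcal L$ as $\ell_z-\varepsilon q_z$, where $\ell_z$ is affine and $q_z$ is zero or a quadratic monomial. We have $q_z\ne0$ only when $z$ is one of $\mu_{h_j},g_j,h_{j+1}$ with $j<m$. In these cases $\ell_z$ is, respectively,
$$4h_j-b_j,\qquad 4\mu_{g_j}-\mu_{g_{j+1}},\qquad 4\mu_{h_{j+1}}.$$
Each of these is homogeneous with integer coefficients. Let $\mathcal L_{\le2}$ be the part of $\mathcal L$ of degree at most two. Then $G=G_2+\varepsilon G_3+\varepsilon^2G_4$, where
$$G_2=\mathcal L_{\le2}+\sum_z\ell_z^2,\qquad G_3=-\sum_{j<m}\mu_{h_j}g_jh_{j+1}-2\sum_z\ell_zq_z,\qquad G_4=\sum_zq_z^2.$$
The polynomials $G_3$ and $G_4$ are homogeneous and integral. All three are $O(1)$-sparse, because $\mathcal L$ is $O(1)$-sparse and only two of the $\ell_z$ have a constant term. The homogeneous quadratic part of $G_2$ is
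$$\mu^{\mathsf T}Ry+\|Ry\|^2+\|R^{\mathsf T}\mu\|^2\ \ge\ -3\|x\|^2+4\|x\|^2=\|x\|^2.$$

**Step 2: integer coefficients.** Using $2zz'=(z+z')^2-z^2-z'^2$, write $G_2=\sum_\ell r_\ell\,\ell^2$. Here each $\ell$ has the form $1$, $x_v$, $1+x_v$ or $x_v+x_{v'}$, and the $r_\ell$ are rationals of size $O(1)$. Each variable, and also the constant $1$, occurs in $O(1)$ of the forms $\ell$.

For each $\ell$, choose $c_\ell\in[1/2,3/2]$ with $r_\ell+c_\ell\in\mathbb Z$. Take $B_\ell,b_\ell$ from Lemma 11 for $c_\ell$, and a vector $w_\ell$ of new variables. Replace $G_2$ by
$$G_2+\sum_\ell\bigl\|B_\ell^{\mathsf T}w_\ell-\ell(x)B_\ell^{-1}b_\ell\bigr\|^2=\sum_\ell\Bigl((r_\ell+c_\ell)\,\ell(x)^2+\|B_\ell^{\mathsf T}w_\ell\|^2-2\ell(x)\,b_\ell^{\mathsf T}w_\ell\Bigr).$$
The right side shows that the new polynomial is integral and $O(1)$-sparse.

The added squares vanish at $w_\ell^*=\ell(x^*)(B_\ell^{\mathsf T})^{-1}B_\ell^{-1}b_\ell$. So $(x^*,w^*)$ is a critical point of the new $G$ with value $\xi$. Moreover,
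$$\|w^*\|_1=O\Bigl(\sum_\ell|\ell(x^*)|\Bigr)=O(1).$$

Let $\ell^\circ$ be the linear part of $\ell$, and put $\rho_\ell=B_\ell^{\mathsf T}w_\ell-\ell^\circ(x)B_\ell^{-1}b_\ell$. The new homogeneous quadratic part is at least $\|x\|^2+\sum_\ell\|\rho_\ell\|^2$. We have $\|w_\ell\|=O(\|\rho_\ell\|+|\ell^\circ(x)|)$ and $\sum_\ell\ell^\circ(x)^2=O(\|x\|^2)$. Hence this quadratic part is at least $c(\|x\|^2+\|w\|^2)$ for an absolute constant $c>0$.

**Step 3: normalisation.** Substitute $0$ for every variable that vanishes at the critical point. Change the sign of every variable that is negative there. Finally, replace each variable $z$ by $Cz$, where $C$ is a sufficiently large absolute integer. These operations preserve integrality, $O(1)$-sparsity, (b) and (c), and they yield (a) and (d). ∎

## 5. Tame patterns of prescribed density

Call a real number *admissible* if it is rational, or if $k\ge4$ and it is algebraic.

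**Proposition 12.** *There are integers $q\ge4$ and $D\ge k$, and rationals $0<\alpha<\beta$, all depending only on $k$, with the following property. For every admissible $\gamma\in[\alpha,\beta]$ there is a minimal $D$-tame pattern $A$ with $q$ classes, $\nu(A)=\gamma$ and $\Lambda(A)\ge q-1+\theta$.*

*Proof.* Take $K$ from Proposition 10, and put $L=7K^3$ and $q=20kL$. Let $n$ be an integer that is sufficiently large in terms of $k$. In this proof, constants in $O(\cdot)$ depend only on $k$, and in particular not on $n$.

Given an admissible $\xi\in[0,1]$, apply Proposition 10 with $\varepsilon=1/n$. Below, the index $d$ takes only the value $2$ if $k=3$, and the values $2,3,4$ if $k\ge4$. In both cases $G=\sum_dn^{2-d}G_d$.

**Zero–one layers.** Let $W=V\sqcup\{u\}$. On $\mathbb R^W$ we use the linear coordinates $t=\sum_{v\in W}x_v$ and $y=x|_V$. Write $G_2=g_0+\sum_v g_vy_v+\frac12y^{\mathsf T}Hy$ with $H$ symmetric, and define
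$$Q_2=(L+g_0)t^2+t\sum_vg_vy_v+\tfrac12y^{\mathsf T}Hy,\qquad Q_d=Lt^d+G_d(y)\quad(d\ge3).$$
By Proposition 10(a) and $\sum_vg_v^2\le K^3$,
$$Q_2\ge\tfrac12\bigl(t^2+\|y\|^2\bigr)\quad\text{on all of }\mathbb R^W.\tag{5}$$

We define integer arrays $M_d$ on $W^d$. For $d=2$, put
$$M_2(v,v')=2L+2g_0+g_v+g_{v'}+H_{vv'},$$
where coefficients indexed by $u$ are zero. For $d\ge3$, start with the constant array $L$ and add the coefficient of each monomial of $G_d$ at one ordering of its variables. All entries of these arrays lie in $\{1,\dots,3L\}$.

For $1\le j\le3L$, define the multilinear form
$$Q_{d,j}(x^1,\dots,x^d)=\sum_{M_d(v_1,\dots,v_d)\ge j}x^1_{v_1}\cdots x^d_{v_d}.$$
With $\omega_2=1/2$ and $\omega_3=\omega_4=1$, we have
$$\omega_d\sum_jQ_{d,j}(x,\dots,x)=Q_d(x),\qquad Q_{2,1}(x,x)=t^2.\tag{6}$$

Each $Q_{d,j}$ is $O(1)$-sparse in the coordinates $(t,y)$ of its arguments. For $d\ge3$, its coefficient array is constant except at the monomials of $G_d$. For $d=2$, write its coefficient array as $m_0+m_v+m_{v'}+m_{vv'}$, where terms indexed by $u$ are zero. Then $m_v=0$ unless $g_v\ne0$, and $m_{vv'}=0$ unless $H_{vv'}\ne0$ or $g_vg_{v'}\ne0$.

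**The pattern.** Assign distinct integers $r\in\{1,\dots,9L\}$ to the pairs $(d,j)$. Give the pair $(d,j)$ the offsets
$$(p_1,\dots,p_k)=\begin{cases}(0,0,r,2r,\dots,(k-2)r),&d=2,\\ (0,r,2r,\dots,(k-1)r),&d\ge3.\end{cases}$$
For $i\in\mathbb Z_q$, the multiset $\{i+p_1,\dots,i+p_k\}$ is nonconstant and lies in an arc shorter than $q/2$. So it determines $i$, $d$ and $j$.

Let $V(A)=\mathbb Z_q\times[n]\times W$. The vertex $(i,b,v)$ has *class* $i$, *block* $(i,b)$ and *label* $v$. The non-edges of $A$ are:

1. all tuples within one class;
2. for each $i,b,d,j$, all permutations of the tuples $(z_1,\dots,z_k)$ in which $z_a=(i+p_a,b,v_a)$ for $a\le d$, the vertex $z_a$ is any vertex of class $i+p_a$ for $a>d$, and $M_d(v_1,\dots,v_d)\ge j$.

For a weighting $x$ of $A$, let $s_i$ be the weight of class $i$, and let $x^{i,b}\in\mathbb R^W$ be the weighting of block $(i,b)$. Counting orderings, and using the symmetry of $M_2$, we get
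$$N_A(x)=\sum_is_i^k+k!\sum_{i,d,j}\omega_d\Bigl(\prod_{a>d}s_{i+p_a}\Bigr)\sum_{b=1}^nQ_{d,j}\bigl(x^{i+p_1,b},\dots,x^{i+p_d,b}\bigr).\tag{7}$$

**Convexity.** Let $\zeta$ be the vector of all the block coordinates $(t^{i,b},y^{i,b})$. Regard the right side of (7) as a polynomial $\Phi(s,\zeta)$ in independent variables.

The outer sum over $(i,d,j)$ has $O(1)$ terms. Each inner sum is a homogeneous polynomial $R(\zeta)$ of degree $d\ge2$. It is $O(1)$-sparse, because different values of $b$ use disjoint variables. Bounding the row sums of its Hessian and then applying Euler's identity gives
$$\|\nabla^2R\|=O(\|\zeta\|^{d-2}),\qquad\|\nabla R\|=O(\|\zeta\|^{d-1}),\qquad|R|=O(\|\zeta\|^d).$$
So within distance $\rho\le1$ of $(\mathbf 1,0)$, the Hessian of $\Phi$ differs by $O(\rho)$ in norm from its value at $(\mathbf 1,0)$. By (5) and (6), the Hessian form at that point is
$$k(k-1)\|\dot s\|^2+2\,k!\sum_{i,b}Q_2(\dot t^{i,b},\dot y^{i,b})\ \ge\ \|\dot s\|^2+\|\dot\zeta\|^2.$$
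Hence $\Phi$ is strictly convex on a ball $\mathcal B$ about $(\mathbf 1,0)$ whose radius depends only on $k$.

**The optimum.** We minimise $N_A$ over weightings $x\ge0$ with $|x|=q$. Call such a weighting *symmetric* if all blocks have the same coordinates. These are then $(1/n,y/n)$, where $y\ge0$ and $\sum_vy_v\le1$. By (6) and (7), a symmetric weighting has
$$N_A(x)=q\Bigl(1+\frac{k!}{n}\bigl(\kappa+G(y)\bigr)\Bigr),\qquad\text{where }\kappa=L\sum_dn^{2-d}\le3L.\tag{8}$$
Taking $y=y^*$ shows that the minimum is at most $q+O(1/n)$.

Now consider any minimiser. For $s\ge0$ we have $s^k\ge1+k(s-1)+(s-1)^2$, so $\sum_is_i^k\ge q+\|s-\mathbf 1\|^2$. All the other terms of (7) are nonnegative. Thus $\|s-\mathbf 1\|^2=O(1/n)$, and in particular every $s_i\ge1/2$. The terms with $(d,j)=(2,1)$ then give $\sum_{i,b}(t^{i,b})^2=O(1/n)$. Since $\|y^{i,b}\|\le t^{i,b}$, we get $\|\zeta\|^2=O(1/n)$.

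So for large $n$, every minimiser has $(s,\zeta)\in\mathcal B$. The same holds for every symmetric weighting, since there $s=\mathbf 1$ and $\|\zeta\|^2\le2q/n$.

The map $x\mapsto(s,\zeta)$ is linear and injective, so strict convexity shows that the minimiser is unique. Translations of $\mathbb Z_q$ and permutations of $[n]$ are automorphisms of $A$, so the minimiser is symmetric. By (8), $G$ is strictly convex on $\{y\ge0:\sum_vy_v\le1\}$. Its minimum there is therefore attained at the critical point $y^*$.

By Proposition 10(d), every vertex of $A$ receives positive weight, including those with label $u$. Thus $A$ is minimal, and
$$\nu(A)=q^{1-k}\Bigl(1+\frac{k!}{n}(\kappa+\xi)\Bigr).\tag{9}$$
In particular, $\Lambda(A)=q-O(1/n)\ge q-1+\theta$ for large $n$.

None of our conditions on $n$ depends on $\xi$. Fix $n$, and let $\alpha$ and $\beta$ be the values of (9) at $\xi=0$ and $\xi=1$. The right side of (9) is an increasing affine function of $\xi$ with rational coefficients. So it takes every admissible value in $[\alpha,\beta]$.

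**Tameness.** Suppose that $((i,b,u),\mathbf y)$ is a non-edge, and replace its first entry by $(i,b,v)$. The result can be an edge only if the non-edge is of type 2, the replaced entry is one of $z_1,\dots,z_d$, and the replacement changes the value of $M_d$. In that case, either $g_v\ne0$, or $y_v$ occurs in a monomial of $G_d$ that contains the variable of one of the other $d-1$ labels. By sparsity, at most $\Delta=13K$ labels $v$ have this property. So $(i,b,u)$ represents every sequence that contains $\Delta+k$ distinct vertices of the block $(i,b)$.

Put $D=nk(\Delta+k)$. A sequence of $D$ vertices from one class has at least $k(\Delta+k)$ terms in one block. Either some vertex occurs $k$ times, or at least $\Delta+k$ distinct vertices of that block occur. In both cases the sequence has a representative. Hence $A$ is $D$-tame. ∎

## 6. Proof of Theorem 1

Take $q,D,\alpha,\beta$ from Proposition 12. Choose an integer $m_0\ge D^k$ with $(1+1/m_0)^{k-1}\le\beta/\alpha$, and put $\delta_k=\beta/m_0^{k-1}$. The intervals $[\alpha/m^{k-1},\beta/m^{k-1}]$ with $m\ge m_0$ cover $(0,\delta_k]$.

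Let $x\in[1-\delta_k,1)$ be admissible. Choose $m\ge m_0$ such that $\gamma=(1-x)m^{k-1}$ lies in $[\alpha,\beta]$. The number $\gamma$ is admissible, so Proposition 12 gives a pattern $A$ with $\nu(A)=\gamma$ that satisfies the hypotheses of Proposition 9. Therefore
$$x=1-\frac{\nu(A)}{m^{k-1}}\in\Pi^{(k)}.\qquad∎$$

We have not tried to optimise $\delta_k$. The assumption $k\ge4$ is needed only to realise the quartic form $G_4$. We do not know whether $\Pi^{(3)}$ contains all algebraic numbers in some interval $[1-\delta,1)$.
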